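\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}\newcommand{\OO}{\mathbb O}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}
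\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fM}{\mathfrak M}\newcommand{\fB}{\mathfrak B}\newcommand{\fL}{\mathfrak L}
\newcommand{\fF}{\mathfrak F}\newcommand{\fu}{\mathfrak u}\newcommand{\fm}{\mathfrak m}
\newcommand{\fe}{\mathfrak e}\newcommand{\dd}{\mathbf d}\newcommand{\eps}{\varepsilon}

\title{The density of hyperplane sections of an elliptic curve\\ having squarefree discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Poonen's arithmetic Bertini conjecture, with sections ordered by height, for regular projective arithmetic surfaces whose generic fibre is an elliptic curve of odd degree. For an arbitrary embedding we prove it for hypersurfaces of even degree. The $abc$ conjecture is not used. The main step is a tail estimate with a power saving for the discriminant of a linear system on an elliptic curve. In place of orbits in a coregular representation, we count Hermitian bundles, using reduction theory for a loop group and equidistribution of semisimple periods.
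\end{abstract}
\tableofcontents

\section{Introduction}

This paper determines how often a hypersurface section of an arithmetic elliptic surface is regular. Poonen \cite[\S5]{Po} predicted that the regular hypersurface sections of a regular projective scheme $\cX$ over $\Z$ have density $\zeta_\cX(\dim\cX+1)^{-1}$ in the limit of large degree. He proved this assuming $abc$, for a density defined by iterated limits over boxes. The obstacle to an unconditional proof is the need to bound the number of sections whose discriminant is divisible by the square of a large prime. X.~Wang \cite{Wa} has proved unconditional results in which the primes lie in a restricted range.

Bhargava, Shankar and Wang overcame this obstacle for monic polynomials \cite{BSW1} and for binary forms \cite{BSW2}, ordered by height. The second result settles the case $\cX=\PP^1_\Z$. They attach to a polynomial with $p^2\mid\Delta$ an extra integral orbit in a coregular representation. This orbit is reducible over $\Q$, and the geometry of numbers shows that such orbits are rare. Oller \cite{Ol} interpreted the construction through Vinberg theory, and so treated the discriminant on $\mathfrak t/W$ for every root system of type $ADE$. We know of no published unconditional density theorem for an arithmetic surface of positive genus.

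Our starting point is that a complete linear system of degree $n$ on an elliptic curve is the elliptic analogue of $\mathfrak t/W$ in type $A_{n-1}$; see \cite{Lo}. In the $ADE$ families the degree of the discriminant is less than twice the sum of the weights of the variables, and here it is exactly twice that sum. The extra integral object can still be constructed. However, it is a point of a moduli stack of bundles, and there is no linear representation in which to count it.

Let $E/\Q$ be an elliptic curve and $L$ a line bundle of degree $n$ on $E$. We will assume:
\begin{equation}\label{hyp}
n\ge5,\quad\text{and either $n$ is odd or $L$ is the square of a line bundle on $E$.}\tag{$*$}
\end{equation}
Densities in a lattice are taken in the balls $\|s\|\le X$ of a fixed norm, as $X\to\infty$.

\begin{theorem}\label{bertini}
Let $\cX\subset\PP^N_\Z$ be a regular closed subscheme, flat over $\Z$, with generic fibre $E$. If $\cO_E(d)$ satisfies \eqref{hyp}, then the sections $s\in H^0(\cX,\cO(d))$ with regular divisor have a density $\mu_d$, which is the product of the local densities. As $d\to\infty$ through such values,
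\[
\mu_d\longrightarrow\zeta_\cX(3)^{-1}.
\]
\end{theorem}

All large $d$ are allowed if $E$ has odd degree (for instance, if it is a plane cubic) or if $\cO_E(1)$ is a square. All large even $d$ are always allowed.

Fix a lattice $\Lambda\subset H^0(E,L)$. Let $\Delta$ be the primitive integral form on $\Lambda$ that defines the dual hypersurface of $E$. It is irreducible, of degree $2n$ in $n$ variables. Write $\rho_p$ for the proportion of $s\in\Lambda/p^2\Lambda$ with $p^2\nmid\Delta(s)$.

\begin{theorem}\label{sqfree}
Under \eqref{hyp}, the $s\in\Lambda$ with $\Delta(s)$ squarefree have density $\prod_p\rho_p$.
\end{theorem}

Both theorems are consequences of a tail estimate.

\begin{theorem}\label{tail}
Under \eqref{hyp}, there is $\delta>0$ such that for all $X,M\ge1$,
\[
\#\{s\in\Lambda:\ \|s\|\le X,\ p^2\mid\Delta(s)\text{ for some prime }p>M\}\ll X^n/M+X^{n-\delta}.
\]
\end{theorem}

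The proof does not give a value for $\delta$, and it does not apply in genus at least two. The second condition in \eqref{hyp} is used only to choose a parity in Section~\ref{averaging}.

In Section~\ref{prelim} we introduce self-dual torsion sheaves on $E$ and identify them with Hermitian bundles. We also set up a language for counting up to factors $X^{o(1)}$. Section~\ref{construct} attaches a reducible self-dual sheaf to a section with $p^2\mid\Delta(s)$.

A self-dual sheaf determines certain quadratic lattices, and we distinguish the cusp from the main body according to their shape. Section~\ref{reduction} treats the cusp. We show that a point there can be traded for points of smaller height, with a strict gain outside one explicit case. Section~\ref{counting} treats the main body. A Lagrangian modification converts its points into $\SL_2$-bundles over orders in number fields. We count these by a Tamagawa number, and we show that few of them come from reducible sheaves by using the theorem of Einsiedler, Margulis and Venkatesh \cite{EMV}. The three theorems are deduced in Section~\ref{final}.

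\section{Preliminaries}\label{prelim}

Put $r=1$ if $n$ is even and $r=2$ if $n$ is odd, and write $2m=rn$. Thus $m\ge3$. We fix a trivialisation of $\omega_E$.

\subsection{Self-dual sheaves}

A \emph{self-dual sheaf} is a torsion sheaf $\theta$ on $E$ whose divisor $Z$ lies in $|L|$, with a symmetric isomorphism $\theta\cong\mathcal Ext^1(\theta,L^{-1})$. Let $\fM\to|L|$ be their moduli stack. A non-zero section $s$ of $L$, with divisor $Z$, makes $\cO_Z$ into a self-dual sheaf $\theta_s$. We call $\theta$ \emph{reducible} over a field if it is isomorphic to some $\theta_s$ over that field.

Using a local coordinate on $E$, we see that $\fM\to|L|$ is \'etale locally a pullback of the characteristic polynomial map on symmetric $n\times n$ matrices modulo $\mathrm O_n$. By \cite{KR} this map is flat, and it is \'etale on its regular locus, which is dense in every fibre. The non-regular locus lies over $\Delta=0$, so it has codimension at least two in $\fM$. If $Z$ is reduced, the fibre has one geometric point, with automorphism group $\mu_2^n$. If the only multiple point of $Z$ is a double point, the fibre has two geometric points, of codimensions $0$ and $1$.

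\begin{lemma}\label{thin}
Let $L'$ be a line bundle of degree $k\ge3$ on an elliptic curve over $\Q$. Let $K$ be a number field and $\eta$ a line bundle of order two defined over $K$. For $Z\in|L'|(\Q)$ outside a thin set, $Z_K$ has Galois group $S_k$, and the double cover of $Z_K$ defined by $\eta$ is not pulled back from $K$.
\end{lemma}
\begin{proof}
By Hilbert's irreducibility theorem it suffices to treat the universal divisor $\mathcal Z$, whose geometric monodromy is $S_k$. Suppose that its double cover comes from a rational function $c$ on $|L'|$. Over each prime divisor of $|L'|$ some sheet of $\mathcal Z$ is unramified. So $c$ has even divisor and is geometrically a square. But $\mathcal Z$ is a projective bundle over the curve, so its double cover is geometrically connected.
\end{proof}

\subsection{Hermitian bundles}

Let $Y$ be the fine moduli space of stable bundles of rank $r$ and degree $m$ on $E$, with universal bundle $\cP$. The determinant identifies $Y$ with $\Pic^m(E)$ \cite{At}. The involution $\sigma(W)=W^\vee\otimes L$ has four geometric fixed points. At each of them we have a perfect pairing $W\otimes W\to L$. If $r=1$, all four pairings are symmetric. If $r=2$, the one with $\det W\cong L$ is alternating and the other three are symmetric. Let $R=\Spec F\subset Y$ be the scheme of symmetric points, and write $W_P$ for the bundle attached to a point $P\in R$.

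There is a perfect pairing $\cP\otimes\sigma^*\cP\to L\boxtimes\cN$, with $\cN$ a $\sigma$-linearised line bundle on $Y$. A \emph{Hermitian bundle} is a bundle $\cV$ of rank $2m$ on $Y$ with a perfect pairing $\cV\otimes\sigma^*\cV\to\cN$ that is compatible with $\sigma$. These are anti-invariant bundles in the sense of \cite{Ze}, twisted by $\cN$. Their slope is $\mu=\frac12\deg\cN$. For $P\in R$, the fibre $Q_P=\cV|_P$ is a quadratic space.

The functor $\Phi(\theta)=Rp_{Y*}(\cP\otimes\theta)$ is a derived equivalence. It identifies torsion sheaves of length $n$ with semistable bundles of rank $2m$ and slope $\mu$ \cite{At,Br}. By Serre duality it matches the two dualities above, and fixing $L$ amounts to fixing the class of $\det\cV$. So $\fM$ is the semistable locus in the stack $\fB$ of Hermitian bundles with this determinant class, and $Q_P=H^0(\theta\otimes W_P)$.

Write $\ad\cV$ for the sheaf of skew-adjoint endomorphisms, viewed on $Y/\sigma$. Deformations of $\cV$ are unobstructed and the determinant map is smooth. Hence $\fB$ is smooth, with canonical bundle $\det R\Gamma(\ad\cV)$. Since $\fM\to|L|$ is \'etale outside codimension two,
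\begin{equation}\label{canonical}
\omega_{\fM}^{-1}\cong\cO(n).
\end{equation}

An isotropic subbundle $\cF\subset\cV$ of rank $k$ filters $\ad\cV$ with graded pieces $\fu_j$ for $-2\le j\le2$. Here $\fu_1=\mathcal Hom(\cF^\perp/\cF,\cF)$, and $\fu_2$ is the skew part of $\mathcal Hom(\cV/\cF^\perp,\cF)$. Put $\nu=k\mu-\deg\cF$, and let $4\nu_0$ be the number of symmetric fixed points minus the number of alternating ones. Riemann--Roch and the Lefschetz formula for $\sigma$ give
\begin{equation}\label{chi}
\chi(\fu_{\pm1})=\mp2\nu(m-k),\qquad\chi(\fu_{\pm2})=\mp k\nu-k\nu_0.
\end{equation}
For $\fB$ we have $\nu_0=1/r$ and $\nu\in\frac1r\Z$.

If $\cV$ is unstable, the part $\cF$ of its Harder--Narasimhan filtration with slopes greater than $\mu$ is isotropic. Comparing the dimension of $\fB$ with that of the stack of pairs $(\cV,\cF)$, we find that such bundles have codimension at least
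\begin{equation}\label{codim}
-\chi(\fu_{-1})-\chi(\fu_{-2})=2|\nu|(m-k)+k(|\nu|+\nu_0).
\end{equation}
In particular $\fB\setminus\fM$ has codimension at least $m$.

\subsection{Lagrangian modifications}\label{modif}

Let $\fL$ classify $\cV\in\fB$ together with a Lagrangian $\ell\subset\cV|_R$. The preimage $\cV'\subset\cV$ of $\ell$ is Hermitian with values in $\cN'=\cN(-R)$, and it is alternating at all four fixed points. Let $\fB'$ be the stack of such bundles, with the corresponding determinant class. To recover $\cV$ is to choose a Lagrangian in the symplectic space $S=\cV'|_R$. Thus both maps
\[
\fB\longleftarrow\fL\longrightarrow\fB'
\]
are smooth and projective, and the fibres of the second are Lagrangian Grassmannians.

The linearisation of $\cN'$ has the same sign at every fixed point, so $\cN'$ descends to $Y/\sigma\cong\PP^1$. Hence $\cV'$ has integral slope $\mu'$, and $A\otimes\sigma^*A\cong\cN'$ for every $A$ in $E'=\Pic^{\mu'}(Y)$. Define the \emph{parity} of $\cV'$ to be that of $h^0(\cV'\otimes A^{-1})$.

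\begin{lemma}\label{parity}
The parity is locally constant and independent of $A$. It changes when $\ell$ is moved to the other ruling at one geometric point of $R$.
\end{lemma}
\begin{proof}
We follow Mumford \cite{Mu}; see also \cite{Ze}. Consider the Laurent tails of $\cV'\otimes A^{-1}$ along $R$, from order $-N$ up to order $N-1$, with $N$ large. The sum of the residues of the Hermitian pairing is a non-degenerate form on this space. It is symmetric, because the fibres are alternating. The tails of global sections with poles along $R$ form a Lagrangian, and so do the regular tails. Their intersection is $H^0(\cV'\otimes A^{-1})$, which proves the first claim. Two choices of $\ell$ that meet in codimension one give spaces of regular tails that meet in codimension one. This proves the second claim.
\end{proof}

By the Fourier--Mukai transform for $E'\times Y$, a semistable $\cV'$ corresponds to a torsion sheaf $M$ of length $2m$ on $E'$ with an alternating duality. Let $\fM'\subset\fB'$ be the open substack on which $M$ is locally free of rank two on a divisor $Z'$ of degree $m$. The class of $2Z'$ is fixed, so each geometric component of $\fM'$ lies over a linear system $\PP^{m-1}$. The fibres of $\cV'$ at the geometric points of $R$ are
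\[
S_P=H^0(M\otimes\lambda_P),
\]
where the $\lambda_P$ are distinct square roots of one line bundle on $E'$.

Let $\cA$ be the bundle of algebras $H^0(\cO_{Z'})$ on $\PP^{m-1}$. The ideal sequence of $Z'$ shows that $\det\cA\cong\cO(-m)$. The component of $\fM'$ is the classifying stack of $\Res_{\cA}\SL_2$, whose Lie algebra has determinant $\cO(-3m)$. Therefore
\begin{equation}\label{canonical2}
\omega_{\fM'}^{-1}\cong\cO(4m).
\end{equation}

\begin{lemma}\label{Xi}
The complement of $\fM'$ in the even part of $\fB'$ has codimension at least three. There is a closed subset $\Xi\subset|L|$, defined over $\Q$ and of codimension at least two, with the following property. If $\theta$ lies over $|L|\setminus\Xi$, then every even geometric component of the fibre of $\fL$ over $\theta$ meets the preimage of $\fM'$.
\end{lemma}
\begin{proof}
For unstable $\cV'$ and general $A$ we have $h^0(\cV'\otimes A^{-1})=|\nu|$. So $|\nu|\ge2$ in the even part, and \eqref{codim} with $\nu_0=-1$ is at least $m\ge3$. On the semistable locus the local model is the symmetric pair $(\GL_{2m},\Sp_{2m})$. Its non-regular locus has codimension at least four in each fibre of the flat quotient map. This proves the first assertion.

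By smoothness, the $\theta$ for which a whole even component misses $\fM'$ have codimension at least three in $\fM$. Over the generic point of a divisor of $|L|$, all points of $\fM$ have codimension at most two. So we may take $\Xi$ to be the closure of the image of these $\theta$.
\end{proof}

\subsection{Integral structures}

Factors $X^{o(1)}$ will not matter, and we discard them by working in an ultrapower of $\R$ over a countable index set. The point of view is that of globally valued fields \cite{GVF}. Fix an infinite hyperreal $X$. The \emph{exponent} of a positive hyperreal $T$ is the standard part of $\log T/\log X$. Inside the ultrapower of the adeles of $\Q$, define the $\Q$-algebras
\[
\A=\Big\{x:\sum_v\log^+|x_v|=O(\log X)\Big\},\qquad
\OO=\Big\{x:\sum_v\log^+|x_v|=o(\log X)\Big\}.
\]
Let $\KK$ be the field of hyperrationals lying in $\A$. We think of these three rings as a complete curve $C$. A \emph{$C$-point} of a stack over $\Q$ consists of a $\KK$-point, an $\OO$-point and an isomorphism between them over $\A$. Tensoring the rings with a number field $K$ gives $C_K$. A vector over $\OO$ is \emph{unimodular} if its coordinates generate the unit ideal.

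Normalising place by place shows that $\PP^N(\OO)=\PP^N(\A)$, and that projective $\OO$-modules of constant rank are free. In particular, along a projective morphism, every lift of a $C$-point over $\KK$ extends uniquely to a lift over $C$.

A vector bundle on $C$ is a Euclidean lattice, taken up to distortion $X^{o(1)}$. Its degree is minus the exponent of its covolume. The degree of a bundle on $C_K$ is its degree as a bundle on $C$. By classical reduction theory, every bundle on $C_K$ is a sum of line bundles $\cO(a_i)$ of real degrees $a_i$, which we call its \emph{slopes}. An orthogonal bundle of rank $2m$ that is split over $\KK\otimes K$ is a sum of hyperbolic planes $\cO(a_i)\oplus\cO(-a_i)$, with $a_1\ge\dots\ge a_m\ge0$.

We put $H^0(V)=V_\KK\cap V_\OO$. For instance, on $C$ the set $H^0(\cO(a))$ consists of the numbers of size at most $X^{a+o(1)}$ with denominator $X^{o(1)}$. It is zero when $a<0$.

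For a $C$-point $y$ of $\fB$ or $\fB'$, let $\kappa(y)$ be the degree of the pullback of the anticanonical bundle. By \eqref{canonical}, a $C$-point $\theta$ of $\fM$ whose divisor has height $X^{h+o(1)}$ satisfies $\kappa(\theta)=nh$.

\begin{defi}
A $C$-point $\theta$ of $\fM$ is \emph{admissible} if:
\begin{enumerate}
\item its divisor is a $C$-point of $|L|\setminus\Xi$;
\item over $\KK$, its divisor lies in no proper subvariety of $|L|$ defined over $\Q$;
\item for each closed point $P\in R$, the space $Q_P$ is split over $\KK\otimes\Q(P)$.
\end{enumerate}
It is \emph{balanced} if all slopes of all the $Q_P$ are zero.
\end{defi}

\subsection{Dimensions}

We use Hrushovski's coarse dimension, in a countable language that names the objects of this paper and is closed under counting; see \cite[\S2]{BB}. For a tuple $a$ and a countable set $A$, the number $\dd(a/A)$ is the infimum of the exponents of the sizes of the $A$-definable sets containing $a$. We need two properties:
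\begin{itemize}
\item $\dd(ab/A)=\dd(a/bA)+\dd(b/A)$.
\item A decreasing countable intersection of non-empty $A$-definable sets contains an element whose dimension over $A$ is the infimum of the exponents of their sizes.
\end{itemize}

We extend $\dd$ to isomorphism classes of $C$-points as follows. Write the stack, or an open part of finite type, as $[U/\GL_N]$ with $U$ quasi-affine. A $C$-point is a pair $(u,g)\in U(\KK)\times\GL_N(\A)$ with $gu\in U(\OO)$. On ordinary pairs, with $u$ rational and $g$ adelic, define the distance from $(u,g)$ to $(u',g')$ to be
\[
\inf\Big\{\sum_v\log\max(\|k_v\|,\|k_v^{-1}\|):\ k=g'\gamma g^{-1},\ \gamma\in\GL_N(\Q),\ \gamma u=u'\Big\}.
\]
Two $C$-points are isomorphic exactly when their distance is $o(\log X)$. Fix a maximal $1$-separated set, represented by pairs of nearly minimal height, and code a $C$-point by a nearby member of it. A ball of radius $T$ contains $e^{O(T+1)}$ members. Hence the dimension of the code is independent of the choice, and we call it the dimension of the $C$-point.

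\begin{lemma}\label{full}
A point $z\in\PP^{N-1}(\KK)$ of height $X^{h+o(1)}$ has $\dd(z)\le Nh$. Suppose that equality holds and $h>0$. Then $z$ avoids every thin set defined over $\Q$, and its distance at the real place from any hypersurface over $\Q$ is $X^{-o(1)}$. Moreover, it is a $C$-point of the complement of any $\Q$-subvariety of codimension two.
\end{lemma}
\begin{proof}
Each failure places $z$ in a set that is smaller by a power of $X$. For thin sets this is the large sieve \cite[Ch.~13]{Se}. At the real place it is a volume estimate. For a large common divisor of coprime polynomials it is Ekedahl's sieve \cite[\S3]{Bh}, together with Rankin's trick for divisors that have only small prime factors.
\end{proof}

We also need a version of Ekedahl's sieve in which the polynomials vary. Call a polynomial map \emph{primitive} if its coefficients form a unimodular vector.

\begin{lemma}\label{coprime}
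Let $V$ be a bundle on $C$ with slopes $a_i\ge0$. Let $f$ be a primitive polynomial map from $V$ to another bundle on $C$, whose zero locus over $\KK$ has codimension at least two. Given countably many parameters $A$, there is $v\in H^0(V)$ such that $f(v)$ is unimodular, $\dd(v/A)=\deg V$, and $v$ is Zariski generic over any given countable subfield of $\KK$.
\end{lemma}
\begin{proof}
Split both bundles. After scaling by a factor of height $X^{o(1)}$, the components of $f$ have integer coefficients of size $X^{O(1)}$ with no common divisor. Choose an integer vector $v$ at random in the box with sides $X^{a_i+\eps}$.

The reduction of $f$ modulo a prime $q$ vanishes in codimension at least two, except for $O(\log X)$ primes. So the probability that a prime between $(\log X)^2$ and $X^\eps$ divides $f(v)$ is $o(1)$. For larger primes we eliminate one variable, as in Ekedahl's argument. A non-zero resultant of size $X^{O(1)}$ has $O(1/\eps)$ prime factors above $X^\eps$, so these primes contribute $O_\eps(X^{-\eps})$.

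For $q\le(\log X)^2$ and $q^j\le X^\eps$, the probability that $q^j\mid f(v)$ is $O(\min(q^{-1},q^{-cj}))$ for some $c>0$. Hence these primes contribute at most $X^\eps$ to the common divisor, with probability $1-o(1)$. At the real place, the norm of $f(v)$ is at least $X^{-\eps}$ with probability $1-o(1)$. Removing finitely many hypersurfaces changes none of these probabilities. Now let $\eps\to0$ and use the second property of $\dd$.
\end{proof}

Finally, consider a projective line bundle $\PP(\cO(c)\oplus\cO(c'))$ on $C_K$. Its \emph{gap} is $t_0=|c-c'|$. The \emph{degree} $t$ of a section is the degree of the relative tangent bundle along it. The next lemma is read off from the splitting.

\begin{lemma}\label{line}
Either $t=-t_0$ or $t\ge t_0$. If $t_0>0$, the section of degree $-t_0$ is unique, and it is disjoint from every section of degree $t_0$. For $t\ge t_0$, the sections of degree $t$ are given by the unimodular elements of
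\[
H^0\big(\cO(\tfrac{t+t_0}2)\oplus\cO(\tfrac{t-t_0}2)\big),
\]
up to scalars of height $X^{o(1)}$. Each has dimension at most $t$ over the bundle.
\end{lemma}

\section{Constructing bundles}\label{construct}

For $\theta_s$, the subspace $H^0(W_P)\subset Q_P$ is Lagrangian by the residue theorem. The sheaves $\theta_s$ play the role of the Kostant section. The following construction is the analogue of those in \cite{BSW1} and \cite[\S3]{Ol}.

\begin{prop}\label{lift}
Let $s$ belong to the ultrapower of $\Lambda$, with $\|s\|\le X$ and $\dd(s)=n$. Suppose that $p^2\mid\Delta(s)$ for a prime $p>X^{1/2}$. Then there is an admissible $\theta$ with $\theta_\KK=\theta_s$ and $\dd(\theta)\ge\kappa(\theta)=n$, such that for every $P\in R$ the subbundle $H^0(W_P)\subset Q_P$ has a slope $\le0$.
\end{prop}
\begin{proof}
The divisor $Z$ of $s$ has height $X^{1+o(1)}$ and dimension $n$, so Lemma~\ref{full} applies to it. The ring $\OO$ has the internal ring $\Z_p$ as a direct factor. Therefore the reduction of $Z$ modulo $p$ has just one multiple point $x$, which is a rational double point. In a suitable local coordinate $y$, the completed local ring of $Z$ at $x$ is $\Z_p[y]/(y^2-D)$ with $p^2\mid D$. In particular $s\in\fm_x^2$.

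Consider the module
\[
I=\Z_p\,p+\Z_p\,(y/p).
\]
It is stable under $y$, and it is self-dual for the pairing that takes the coefficient of $y$ in a product. So it is a self-dual lattice in $\theta_s$. Moreover $I\cap\cO_{Z,x}=\fm_x$.

Define $\theta$ over $\OO$ by taking $I$ at $x$ and $\theta_s$ at all other finite points. At the real place take $\theta_{s/\|s\|}$, glued to $\theta_s$ by $a\mapsto a\|s\|^{-1/2}$. Then $\theta$ is admissible, $\kappa(\theta)=n$, and $\dd(\theta)\ge\dd(Z)=n$.

Suppose that all slopes of $H^0(W_P)$ are positive. Then, for some $c>0$, this space is spanned by integral sections that vanish at $x$ and have size at most $X^{1/2-c}$. The multiplication map $\Sym^2H^0(W_P)\to H^0(L)\otimes\Q(P)$ is surjective. For $r=1$ this is projective normality. For $r=2$, the orthogonal bundle $W_P$ is geometrically the pushforward of a line bundle of degree $n$ on an \'etale double cover, and we apply projective normality there.

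Taking products and traces, we see that $\Lambda\cap\fm_x^2$ contains $n$ independent vectors of size at most $X$. This lattice has index $p^3$ in $\Lambda$. If $p$ has exponent $u>0$, then $\dd(s/x)\le n-3u$ and $\dd(x)\le2u$. Hence $\dd(s)\le n-u$, a contradiction.
\end{proof}

\section{Reduction theory}\label{reduction}

This section treats the cusp. The method is modelled on Garland's reduction theory for loop groups \cite{Ga}.

\begin{prop}\label{descent}
Let $\theta$ be admissible, and suppose that $Q_P$ has a non-zero slope. Then there is an admissible $\tilde\theta$ with $\kappa(\tilde\theta)<\kappa(\theta)$ and
\begin{equation}\label{gain}
\dd(\theta)-\dd(\tilde\theta)\le\kappa(\theta)-\kappa(\tilde\theta).
\end{equation}
The inequality can be made strict, except possibly in the following \emph{exceptional case}. There is a line bundle $\eta$ on $E_\KK$ with $\eta^2\cong\cO$ such that $\theta_\KK\cong\theta_s\otimes\eta$ for some $s$, and all slopes of $H^0(\eta\otimes W_P)\subset Q_P$ are positive.
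\end{prop}

We fix $P$, and put $K=\Q(P)$ and $f=[K:\Q]$. Let $z$ be a local parameter at $P$ with $\sigma^*z=-z$.

\subsection{Flags and roots}

Let $\fF$ classify $\cV\in\fB$ with an isotropic flag $\ell_1\subset\dots\subset\ell_m$ in $Q_P$. It has $m+1$ fibrations with fibre $\Res_{K/\Q}\PP^1$. The fibrations $\alpha_1,\dots,\alpha_m$ move the flag. The fibration $\alpha_0$ moves $\cV$ among the self-dual lattices between the preimage of $\ell_1^\perp$ and $\cV+z^{-1}\ell_1$. These fibrations correspond to the simple roots of the affine flag variety of the ramified group $\mathrm{SU}_{2m}$. We use the Bruhat decomposition and the Demazure varieties of that flag variety \cite{PR}.

To a $C$-point $b$ of $\fF$ we attach
\[
x(b)=(a_1,\dots,a_m;\ \kappa/2m)\in\R^m\oplus\R,\qquad a_i=\deg(\ell_i/\ell_{i-1}).
\]
A real root $\beta$ defines a linear form $\bar\beta(a)$, and its coroot has the shape $\beta^\vee=(\bar\beta^\vee;-l)$. The forms $\bar\alpha_1,\dots,\bar\alpha_m$ are the usual simple roots of $D_m$, with $l=0$. For the remaining root, $\bar\alpha_0=-2e_1$ and $\alpha_0^\vee=(-e_1;-1)$. Put $\rho=(m-1,\dots,1,0)$. The height of a coroot is then
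\[
\operatorname{ht}\beta^\vee=ml+\langle\rho,\bar\beta^\vee\rangle.
\]

As a section of its $\alpha$-fibre, $b$ has degree $-\bar\alpha(a)$. If $b'$ is a section of the same fibre whose degree is smaller by $2\tau$, then
\begin{equation}\label{move}
x(b')=x(b)+\tau\alpha^\vee.
\end{equation}
For the coordinates $a_i$ this is clear. For the last coordinate, note that $\omega_\fF^{-1}$ has degree $2$ on every simple projective line, and that its degree at $b$ is $\kappa-2\langle\rho,a\rangle$. In particular, passing to a section of opposite degree acts on $x$ by the reflection in $\alpha$.

\subsection{Descending and returning}\label{return}

Choose $b_0$ over $\theta$, with $\dd(b_0/\theta)=0$, whose degrees $a$ satisfy $a_1\ge\dots\ge a_m\ge0$. Let $k$ be the multiplicity of $a_1>0$, and put $\omega=e_1+\dots+e_k$.

One of the translations by $\pm2\omega$ in the affine Weyl group has only inversions $\beta$ with $\bar\beta(\omega)<0$. Repeat a reduced word for this translation indefinitely. Call its letters $\gamma_1,\gamma_2,\dots$ and its successive inversions $\beta_1,\beta_2,\dots$. Every number
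\[
t_i=-\bar\beta_i(a)
\]
is positive.

Suppose that we have constructed $b_0,\dots,b_{i-1}$, with $b_{i-1}$ of degree $t_i$ in its $\gamma_i$-fibre. If this fibre has gap $t_i$, let $b_i$ be its section of degree $-t_i$. By \eqref{move} we can then continue. There are two cases:
\begin{enumerate}
\item[(A)] At some step $j$ the gap is less than $t_j$.
\item[(B)] The process never stops.
\end{enumerate}

Let $\tau$ be a small real number. In case (A), we replace $b_{j-1}$ by a section $\tilde b_{j-1}$ of the same fibre of degree $t_j-2\tau$, and we put $\tilde a=a+\tau\bar\beta_j^\vee$. In case (B), we will replace some $b_j$ by a point $\tilde b_j$ that differs only in its gluing at the real place. The gluing is changed by the value at $X^\tau$ of a one-parameter group of automorphisms over $\KK$, and we will have $\tilde a=a-f\tau\omega$.

In both cases we then go back up the word. We choose $\tilde b_{i-1}$ in the $\gamma_i$-fibre of $\tilde b_i$, of degree $\tilde t_i=-\bar\beta_i(\tilde a)>0$. By \eqref{move}, $\tilde b_i$ has degree $-\tilde t_i$, so it is the unique negative section of that fibre. The endpoint $\tilde b_0$ has degrees $\tilde a$. Let $\tilde\theta$ be its image in $\fB$.

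\begin{lemma}\label{ascend}
For small $|\tau|$, the new chain can be chosen so that $\tilde\theta$ is admissible, and so that the chain has dimension $\sum_{i\le j}\tilde t_i$ over all previous data.
\end{lemma}
\begin{proof}
The chains $(\tilde b_{j-1},\dots,\tilde b_0)$ are sections of a Demazure variety $\Sigma$ over $C$. It is a tower of $j$ bundles with fibre $\Res_{K/\Q}\PP^1$, and it is locally trivial over the base stack. The chains that end outside the open substack $\fM\times_{|L|}(|L|\setminus\Xi)$ form a closed subset. Write this subset as the zero locus of a section $\varphi$ of a relatively ample line bundle tensored with a bundle from the base. The value of $\varphi$ on the old chain is unimodular, so $\varphi$ is primitive. Neither the $\KK$-structure nor the $\OO$-structure of $\Sigma$ depends on $\tau$.

Let $D$ be the divisorial part of the zero scheme of $\varphi$ over $\KK$. The relative anticanonical bundles of the stages of the tower span $\Pic(\Sigma_\KK)\otimes\Q$. After replacing $\varphi$ by a tensor power, we may therefore write $\cO(D)$ as a product of them, with exponents $n_i\in\Z$.

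Let $g$ be an equation of $D$. It is a primitive section of $\cO(D)\otimes\cO(c_\tau)$ for a real number $c_\tau$. In case (A), $c_\tau$ is constant. In case (B), $g$ is an eigenvector of the one-parameter group, so $c_\tau$ is an affine function of $\tau$. Multiplication by $g$ is injective on every fibre. Hence $\varphi=g\varphi'$, where $\varphi'$ is primitive and vanishes over $\KK$ in codimension at least two.

We now apply Lemmas~\ref{coprime} and~\ref{line} one stage at a time. At each stage we use the vector of coefficients of $\varphi'$ with respect to the remaining stages. We also avoid the locus, of codimension two, where the vector in Lemma~\ref{line} is not unimodular. The restriction of $\varphi'$ to the remaining stages is again primitive. By genericity it still vanishes in codimension at least two. We obtain a Zariski generic chain of the required dimension on which $\varphi'$ is unimodular.

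On this chain, $g$ is a non-zero section of a line bundle on $C$ of degree
\[
e(\tau)=c_\tau+\sum_in_i\tilde t_i.
\]
So $e(\tau)\ge0$ for all small $\tau$ of either sign. The function $e$ is affine, and $e(0)=0$ because $g$ is a unit on the old chain. Thus $e$ vanishes identically, and $g$ is a unit on the new chain too.

It follows that $\tilde\theta$ is a $C$-point of $\fM$ that avoids $\Xi$. Its divisor is generic over $\Q$, because the new chain specialises to the old one. Its quadratic space at $P$ contains a Lagrangian, and the other quadratic spaces are unchanged over $\KK$.
\end{proof}

From now on $\tau>0$. The sheaves $\theta_\KK$ and $\tilde\theta_\KK$ have finite automorphism groups. So the dimension of the whole configuration can be computed starting from either of them.

\subsection{Case (A)}

Write $\beta=\beta_j$ and $\beta^\vee=(v;-l)$. Then $x(\tilde b_0)=x(b_0)+\tau\beta^\vee$, so
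\[
\kappa(\theta)-\kappa(\tilde\theta)=2ml\tau.
\]
Since $\beta$ is positive and $\bar\beta(\omega)<0$, there are two possibilities. Either $v=-e_i$ and $l\ge1$, or $v=-e_i\pm e_{i'}$ and $l\ge2$. In both, $i\le k$.

Start from $\tilde\theta$, and let $\phi$ be the dimension of the flag $\tilde b_0$ over it. The flag determines $\tilde b_1,\dots,\tilde b_{j-1}$. By Lemma~\ref{line}, the old chain has dimension at most $\sum t_i$ over these. Hence
\[
\dd(\theta)+\sum\tilde t_i\le\dd(\tilde\theta)+\phi+\sum t_i.
\]
The usual formula for the sum of the inversions of a Weyl group element gives
\[
\sum_{i\le j}(t_i-\tilde t_i)=\tau\sum_{i\le j}\bar\beta_i(v)=\tau(1+\operatorname{ht}\beta^\vee)=\tau(1+ml+\langle\rho,v\rangle).
\]

To bound $\phi$, choose the flag one line at a time. The bundle $\ell_{q-1}^\perp/\ell_{q-1}$ is filtered by line bundles of degrees $\pm\tilde a_q,\dots,\pm\tilde a_m$. Therefore
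\[
\phi\le\sum_{q\le q'}\big((\tilde a_{q'}-\tilde a_q)^++(-\tilde a_{q'}-\tilde a_q)^+\big).
\]
For small $\tau$, only the differences that vanish at $\tau=0$ can contribute. Write the right side as $\tau\psi(v)$. The function $\Psi(v)=\psi(v)+\langle\rho,v\rangle$ is subadditive, and counting terms gives
\begin{align*}
\Psi(-e_i)&\le(m-i)-(m-i)=0\qquad(i\le k),\\
\Psi(e_{i'})&\le(i'-1)+(m-i')=m-1,\\
\Psi(-e_{i'})&\le2(m-i')+2+(i'-1)-(m-i')=m+1.
\end{align*}
So $\dd(\theta)-\dd(\tilde\theta)$ is at most $(ml+1)\tau$ for the first possibility, and at most $(ml+m+2)\tau$ for the second. As $m\ge3$, both bounds are less than $2ml\tau$. Thus \eqref{gain} is strict in case (A).

\subsection{Case (B)}

Let $\cV$ be the bundle of $\theta$, with completion $\widehat\cV$ at $P$. For even $N$, let $\cV_N$ be the bundle reached after $N/2$ copies of the reduced word. Consecutive sections of the chain are disjoint, so the chain lies in the open Bruhat cell over $C$. Consequently $(\cV_N+\cV)/\cV$ is a subbundle of $z^{-N}\cV/\cV$, free of rank $k$ modulo $z^N$, whose graded pieces are copies of $\ell_k$.

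This subbundle is the part of maximal slope $a_1$, so these subbundles are compatible as $N$ varies. They define an isotropic direct summand $\widehat\cF\subset\widehat\cV$ of rank $k$. The slopes of $(\cV_N+\cV)/\cV_N$ all equal $-a_1$, so $z^{-N}\widehat\cF$ maps to zero in that quotient. Self-duality now gives
\begin{equation}\label{VN}
\widehat\cV_N=z^{-N}\widehat\cF+\widehat\cF^\perp+z^N\widehat\cV.
\end{equation}

\begin{lemma}
The summand $\widehat\cF$ is the completion of a subbundle $\cF\subset\cV_\KK$.
\end{lemma}
\begin{proof}
We use a slope inequality, in the manner of \cite{Bo}. Let $\mathcal K\subset\cV_\KK$ be the largest subbundle whose completion lies in $\widehat\cF^\perp$, and put $\cQ=\cV_\KK/\mathcal K$. For large $N$, make $B_N=H^0(\cQ(NP))$ a bundle on $C$ as a quotient of $H^0(\cV(NP))$. Give $\cQ|_P$ its structure as a quotient of $Q_P$.

By the maximality of $\mathcal K$, the space $B_N$ injects into a truncation of $z^{-N}(\widehat\cV/\widehat\cF^\perp)$. This injection is a morphism of bundles on $C$, and the slopes of its target all equal $-a_1/f$. Hence
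\[
\deg B_N\le-Na_1\rk\cQ+O(1).
\]
On the other hand, $B_{N+1}\to\cQ|_P$ is surjective over $C$, and $B_N$ maps isomorphically to its kernel over $\KK$. So $\deg B_{N+1}\ge\deg B_N+\deg\cQ|_P$.

Letting $N\to\infty$ gives $\deg\cQ|_P\le-a_1\rk\cQ$. A quotient of $Q_P$ with this property has rank at most $k$. Thus $\widehat{\mathcal K}=\widehat\cF^\perp$, and we take $\cF=\mathcal K^\perp$.
\end{proof}

Let $\fu_q$ and $\fu_q^N$ be the graded pieces that $\cF$ defines in $\ad\cV$ and $\ad\cV_N$. By \eqref{VN} we can fix $N$ with $H^1(\fu_1^N)=H^1(\fu_2^N)=0$. Let $b_j$ be the corresponding point of the chain. For $q=1,2$, the number
\[
c_q=\chi(\fu_q^N)-\chi(\fu_q)=\chi(\fu_{-q})-\chi(\fu_{-q}^N)
\]
is $f$ times the number of $i\le j$ with $\bar\beta_i(\omega)=-q$.

Let $\fe$ be the space of skew-adjoint endomorphisms of $\cV_N$ over $\KK$ that preserve the filtration and act on its three graded pieces by scalars $c,0,-c$. Intersecting with the endomorphisms over $\OO$ makes $\fe$ a bundle on $C$. By the vanishing of $H^1$, it has graded pieces $\KK$, $H^0(\fu_1^N)$ and $H^0(\fu_2^N)$.

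For a large real number $T$, choose $\xi\in H^0(\fe\otimes\cO(T))$ of dimension $\deg\fe+T\rk\fe$ over the old chain. Then $c\ne0$. The eigenspaces of $\xi$ split the filtration and define a one-parameter group of automorphisms of $b_j$ over $\KK$. We use it to change the gluing at the real place, so that norms on $\cF$ are multiplied by $X^\tau$. This is the point $\tilde b_j$ announced in Section~\ref{return}. Its degrees are $a-f\tau\omega$. For its bundle $\tilde\fe$ we have
\[
\deg\fe-\deg\tilde\fe=\tau\sum_{q=1,2}q\chi(\fu_q^N),\qquad\xi\in H^0(\tilde\fe\otimes\cO(T)).
\]

Now start from $\tilde\theta$. The flag $\tilde b_0$ has dimension zero over it, by the bound for $\phi$ above, and determines $\tilde b_j$. In each truncation at $P$, the subbundle $\cF$ is still the part of maximal slope. So $\cF$, and hence $\tilde\fe$, is determined. Choosing $\xi$ recovers $b_j$, and we then choose the old chain. If $T$ is large enough, this gives
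\[
\dd(\theta)+\deg\fe+\sum\tilde t_i\le\dd(\tilde\theta)+\deg\tilde\fe+\sum t_i.
\]
Since $\sum(t_i-\tilde t_i)=\tau\sum qc_q$, we obtain
\begin{equation}\label{ddrop}
\dd(\theta)-\dd(\tilde\theta)\le-\tau\sum_{q=1,2}q\chi(\fu_q).
\end{equation}

The degree of $\omega_\fF^{-1}$ drops by $2t_i$ at step $i$, and the two ends of the chain have the same degrees $a$. Hence $\kappa(\theta)=\kappa(b_j)+2\sum t_i$, and the same holds for the new chain. The weights of the one-parameter group on $\det R\Gamma(\ad\cV_N)$ give
\[
\kappa(b_j)-\kappa(\tilde b_j)=\tau\sum_{q=1,2}q\big(\chi(\fu_{-q}^N)-\chi(\fu_q^N)\big).
\]
Using \eqref{chi}, we deduce that
\[
\kappa(\theta)-\kappa(\tilde\theta)=\tau\sum_{q=1,2}q\big(\chi(\fu_{-q})-\chi(\fu_q)\big)=4m\nu\tau.
\]
This exceeds the right side of \eqref{ddrop} by
\begin{equation}\label{excess}
2\tau\big(\nu(m-k)+k(\nu-1/r)\big).
\end{equation}
Semistability gives $\nu\ge0$. Equality would give a non-zero isotropic subsheaf of $\theta_\KK$, which is impossible because $Z$ is reduced. So $\nu\ge1/r$. This proves \eqref{gain}, with strict inequality unless $k=m$ and $\nu=1/r$.

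In that remaining case, the bound $\nu\ge1/r$ applied to the subbundles of $\cF$ shows that $\cF$ is stable. For each $x\in E$, the space $\operatorname{Hom}(\cF,\cP_x)$ has dimension $r\nu=1$, and $\operatorname{Ext}^1(\cF,\cP_x)=0$. Hence $\cF=\Phi(\eta)$ for a line bundle $\eta$. As $\cF$ is Lagrangian, we get an exact sequence
\[
0\to\eta^{-1}\otimes L^{-1}\to\eta\to\theta_\KK\to0.
\]
Thus $\eta^2\cong\cO$ and $\theta_\KK=\eta|_Z$. The duality on $\theta_\KK$ differs from that of $\theta_s\otimes\eta$ by an element of $H^0(\cO_Z)$. Isotropy says that this element maps to zero in $H^1(L^{-1})$, so it is a constant, which we absorb into $s$. Finally, $H^0(\eta\otimes W_P)=\cF|_P=\ell_m$ has all slopes equal to $a_1$. We are in the exceptional case, and Proposition~\ref{descent} is proved.\qed

\section{Counting reducible bundles}\label{counting}

We turn to the main body.

\begin{prop}\label{body}
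If $\theta$ is admissible and balanced, then $\dd(\theta)\le\kappa(\theta)$. The inequality is strict if $\theta_\KK$ is reducible and $\kappa(\theta)>0$.
\end{prop}

\subsection{Averaging}\label{averaging}

By \eqref{hyp}, the scheme $R$ has a closed point of odd degree. Changing the ruling there changes the parity, by Lemma~\ref{parity}. So the variety of Lagrangians in $\cV|_R$ has an even component defined over $C$. Each $Q_P$ is a trivial split orthogonal bundle, so this component has a dense chart that is a trivial vector bundle.

Apply Lemma~\ref{coprime} to the equations of the complement of $\fM'$ on this chart. Its hypotheses hold by Lemma~\ref{Xi} and admissibility. We get a Lagrangian $\ell$, with all slopes zero, whose modification $y$ is a $C$-point of $\fM'$.

The symplectic bundle $S$ of $y$ is an extension of $\ell$ by $\ell^\vee$, so its slopes are zero. The point $\theta$ is recovered from $y$ by a Lagrangian of degree zero in $S$. Such a Lagrangian has height $X^{o(1)}$, and both relative tangent bundles of $\fL$ have degree zero at our point. Hence
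\begin{equation}\label{transfer}
\dd(\theta)\le\dd(y),\qquad\kappa(\theta)=\kappa(y)=4mh,
\end{equation}
where the divisor $Z'$ of $y$ has height $X^{h+o(1)}$. The last equality is \eqref{canonical2}.

Trivialise $S$, and put
\[
G=\Res_{F/\Q}\Sp_{2m},\qquad H=\Res_{\cA/\Q}\SL_2\subset G.
\]
Here $\cA$ is the algebra of $Z'$, and $H$ is the automorphism group of $y_\KK$. In the rest of this section, rational and adelic points of $H$ and $G$ are understood internally. Write $[H]$ for the adelic quotient of $H$, with its invariant probability measure $\mu_H$.

Changing the gluing of $y$ by an adelic point of $H$ gives another point over $Z'$, and its class depends only on the image in $[H]$. For a Lagrangian $u\subset S$, write $\theta(u)$ for the modification of $y_\KK$ along $u$. Let $W_\eps\subset[H]$ be the set on which the symplectic lattice is within distortion $X^\eps$ of a trivial lattice. Let $W_\eps^{\rm red}\subset W_\eps$ be the subset on which this lattice also has a rational Lagrangian $u$ of height at most $X^\eps$ such that $\theta(u)$ is reducible, with reduced divisor.

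\begin{lemma}\label{mass}
We have $\dd(y/Z')\le3mh$. If equality holds and $\theta_\KK$ is reducible, then $\mu_H(W_\eps^{\rm red})=X^{-o(1)}$ for every $\eps>0$.
\end{lemma}
\begin{proof}
Spreading out the bundle $\cA$ over $\PP^{m-1}_\Z$ gives an order in the algebra of $Z'$. It has covolume $X^{mh+o(1)}$, for a real norm in which multiplication is bounded. Let $B$ be the product of the groups $\SL_2$ of its completions and of a ball of fixed radius at the real place. Elements of $B$ do not change the $\OO$-point of $y$.

The Lie algebra of $\SL_2$ over this order has covolume $X^{3mh+o(1)}$, and the local factor at a prime $q$ is at least $(1-q^{-2})^m$. Since $H$ has Tamagawa number one, $B$ has volume $X^{-3mh+o(1)}$.

At a point of $W_\eps$, the map from $B$ to $[H]$ has fibres of size $X^{O(\eps)}$. Indeed, they inject into the set of rational matrices of height $X^{O(\eps)}$. So each code arising from $W_\eps$ accounts for a subset of $W_{O(\eps)}$ of measure at least $X^{-3mh-O(\eps)}$. These subsets overlap at most $X^{O(\eps)}$ times. The same holds for $W_\eps^{\rm red}$. The code of $y$ arises from $W_\eps$ for every $\eps>0$, and from $W_\eps^{\rm red}$ if $\theta_\KK$ is reducible. Letting $\eps\to0$ proves both claims.
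\end{proof}

Since $\dd(Z')\le mh$, the first part of Proposition~\ref{body} follows from \eqref{transfer}. For the second part, suppose that $\theta_\KK$ is reducible and that $\dd(\theta)=\kappa(\theta)>0$. Then $\dd(Z')=mh>0$, so Lemma~\ref{full} applies to $Z'$. Also $\mu_H(W_\eps^{\rm red})=X^{-o(1)}$. We will contradict this last estimate.

\subsection{Equidistribution}

The centraliser of $H$ in $G$ is finite, and $H(\R)$ has no compact factors. At the real place, $Z'$ is at distance $X^{-o(1)}$ from the discriminant. Decomposing $M$ over the points of $Z'$, we can therefore write $H(\R)=gH_0g^{-1}$, with $\|g\|=X^{o(1)}$ and $H_0$ in a fixed finite set of subgroups. Let $D$ be the least height of a proper rational Lie subalgebra of $\Lie G$ that contains $\Lie H$.

\begin{lemma}\label{intermediate}
The exponent of $D$ is positive.
\end{lemma}
\begin{proof}
Suppose that such a subalgebra $\mathfrak s$ has height $X^{o(1)}$. Extend scalars to a splitting field of $F$. By Lemma~\ref{thin}, $Z'$ still has Galois group $S_m$.

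Suppose first that the projection of $\mathfrak s$ to some $\mathfrak{sp}(S_P)$ is proper. It contains the $m$ long root subalgebras $\mathfrak{sl}_2$, so it is a sum of symplectic algebras indexed by a partition of the points of $Z'$. Galois invariance forces the parts to be single points. The commutant of the projection is then $\cA$, which therefore has height $X^{o(1)}$ as a subspace of $\End S_P$. But $M$ is locally free on $Z'$, so $\cA$ is a subbundle of the trivial bundle $\End S_P$, and its degree is negative. This is a contradiction.

So all projections are surjective. By Goursat's lemma, $\mathfrak s$ identifies two factors, through a similitude $S_P\to S_{P'}$ that commutes with $H$. This similitude is multiplication by a generator of $(\lambda_{P'}\otimes\lambda_P^{-1})|_{Z'}$ whose square is constant. Lemma~\ref{thin} excludes this.
\end{proof}

We recall the result of \cite{EMV} that we need. Let $\Gamma$ be a congruence lattice in the real points of a semisimple $\Q$-group, and let $H_0$ be a connected semisimple subgroup with no compact factors and finite centraliser. By \cite[Theorem 1.3]{EMV} there is $\delta_0>0$ with the following property. For every closed orbit $x_0H_0$ and all large $V$, there is an intermediate group $J\supset H_0$ such that $x_0J$ is closed, has volume at most $V$, and satisfies
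\[
\Big|\int_{x_0H_0}\varphi-\int_{x_0J}\varphi\Big|\le V^{-\delta_0}\mathcal S(\varphi)
\]
for all smooth compactly supported $\varphi$. The measures are probability measures and $\mathcal S$ is a fixed Sobolev norm. Moreover, the height of the rational Lie algebra attached to $x_0J$ is bounded by a fixed power of its volume \cite[\S17]{EMV}.

We need uniformity in the level. For compact quotients this is proved in \cite{ELMW}. In our case it can be deduced from the statement above.

\begin{lemma}\label{equi}
Let $q$ be squarefree and prime to $2\operatorname{disc}F$. Let $\varphi=\varphi_\infty\varphi_f$ be a function on the adelic points of $G$. Suppose that $\varphi_f$ is bounded by $1$, is supported on $G(\widehat\Z)$, and factors through $G(\Z/q)$ modulo scalars. Suppose that $\|g\|$, the support of $\varphi_\infty$, and sufficiently many derivatives of $\varphi_\infty$ are bounded by $T$. Then, for a fixed $c>0$,
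\[
\int_{[H]}\sum_{\gamma\in G(\Q)}\varphi(\gamma x)\,d\mu_H(x)=\int\varphi+O\big((qT)^cD^{-1/c}\big),
\]
where the integral on the right uses the Tamagawa measure of $G$.
\end{lemma}
\begin{proof}
We may assume that $qT$ is less than a small power of $D$. Put $\Gamma=G(\Z)$. Let $\gamma_1=1$, and let $\gamma_2,\dots,\gamma_k$ be the transvections $w\mapsto w+q^{-1}\langle w,v\rangle v$, where $v$ runs over the standard basis vectors and their sum. An element of $\Gamma'=\bigcap_i\gamma_i^{-1}\Gamma\gamma_i$ fixes the line of each such $v$ modulo $q$, so it is scalar modulo $q$.

By strong approximation for $G$ and $H$, the left side is the integral of a function on $\Gamma'\backslash G(\R)$ over the closed orbit of $H(\R)$. The map $x\mapsto(\gamma_ix)_i$ identifies $\Gamma'\backslash G(\R)$ with a closed orbit of the diagonal in the fixed space $(\Gamma\backslash G(\R))^k$. Apply the result above in this space, at $x_0=(\gamma_ig)_i$, with $V$ a small power of $D$.

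After conjugation by $g$, the intersection of $\Lie J$ with the diagonal is a rational subalgebra that contains $\Lie H$. Its height is $(qV)^{O(1)}<D$. Hence $J$ contains the diagonal. The same argument with $k=1$ shows that a fixed compact subset of $\Gamma\backslash G(\R)$ carries at least half of the measure of the $H_0$-orbit.

Suppose that $J$ has larger dimension than the diagonal. Consider the tube of radius $\varrho$ around the part of the diagonal orbit above that compact set. Moving it in a transverse direction inside $J$ gives $q^{-O(1)}\varrho^{-1}$ disjoint translates. So the tube has measure at most $q^{O(1)}\varrho$ in $x_0J$, and measure at least $1/2$ in $x_0H_0$. Taking $\varrho$ to be a large negative power of $2q$ and smoothing the tube contradicts the Sobolev estimate.

Thus $x_0J$ is the diagonal orbit. Our function extends from this orbit to the ambient space with Sobolev norm $(qT)^{O(1)}$, and the lemma follows.
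\end{proof}

\subsection{Applying a sieve}

Let $U$ be the variety of Lagrangians in $S$ over $\KK$. On the open set where $\theta(u)$ lies in $\fM$ and has reduced divisor, the isomorphisms $\theta(u)\cong\theta_s$ up to scaling form a finite \'etale cover of degree $2^{n-1}$. Its monodromy lies in $(\mu_2^n/\mu_2)\rtimes S_n$. If $\theta(u)$ is reducible, the fibre over $u$ has a rational point. Let $T_0\subset\mu_2^n/\mu_2$ be the image of the even sign changes.

\begin{lemma}\label{monodromy}
The geometric monodromy group of this cover contains $T_0$ and surjects onto $S_n$.
\end{lemma}
\begin{proof}
Consider first the same cover over the component of $\fL$ that contains $U$. Even sign changes are automorphisms of $\theta$ with determinant one on each $Q_P$. They preserve the connected components of the variety of Lagrangians, so the monodromy contains $T_0$. After pulling back along $s\mapsto\theta_s$, the Lagrangians $H^0(W_P)$ label the rulings. So the monodromy surjects onto $S_n$.

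The point $y_\KK$ is generic, and the fibres of $\fL\to\fB'$ are connected. Hence the geometric monodromy over $U$ is normal in the group just considered.

By \eqref{move}, $\omega_\fB^{-1}$ is ample on $U$. The unstable locus has codimension at least two in $U$. So \eqref{canonical} shows that $\Delta$ vanishes along a divisor of $U$. This divisor is reduced, because $\fL\to|L|$ is smooth outside codimension two and $U$ is a generic fibre. Its inertia maps to a transposition in $S_n$. The normal closure of such an element surjects onto $S_n$, and it contains $T_0$, as one sees by taking commutators with $T_0$.
\end{proof}

Every coset of the geometric monodromy in the arithmetic monodromy therefore contains a non-trivial translation, which has no fixed point. The cover has bounded degree and coefficients of height $X^{O(1)}$, so it has good reduction at all but $O(\log X)$ primes. At each remaining prime $q$, the Lang--Weil estimate gives a set $\Omega_q\subset U(\F_q)$, of density $\omega_q\gg1$, over which the cover is \'etale and has no rational point. If $u$ reduces into $\Omega_q$, then $\theta(u)$ is not reducible over $\Q_q$.

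Let $\mathcal R$ be the set of these primes up to $X^\eta$, where $\eta>0$ is small. We use Tur\'an's weight
\[
w(u)=\Big(1-\frac1{\#\mathcal R}\sum_{q\in\mathcal R}\omega_q^{-1}\mathbf 1_{\Omega_q}(u)\Big)^2.
\]
It equals $1$ when $u$ avoids every $\Omega_q$, and its mean is $O(1/\#\mathcal R)$.

Fix a standard Lagrangian $u_0$, and put $\varphi_f(k)=w(k^{-1}u_0)$ for $k\in G(\widehat\Z)$. Let $\varphi_\infty$ be a smooth majorant of a ball of radius $X^{O(\eps)}$. If $x\in W_\eps^{\rm red}$, there is $\gamma\in G(\Q)$ such that $\gamma x$ lies in the product of this ball and $G(\widehat\Z)$, and such that $\theta(\gamma^{-1}u_0)$ is reducible. Reducibility over $\Q_q$ is invariant under $H(\Q_q)$. Hence $(\gamma x)^{-1}u_0$ avoids every $\Omega_q$, and $\sum_\gamma\varphi(\gamma x)\ge1$.

Expanding the square, we may apply Lemma~\ref{equi} with levels at most $X^{2\eta}$. We get
\[
\mu_H(W_\eps^{\rm red})\ll X^{O(\eps)}\big(X^{-\eta}+X^{2c\eta}D^{-1/c}\big).
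\]
By Lemma~\ref{intermediate}, the right side has negative exponent if we choose first $\eta$ and then $\eps$ small enough. This contradiction proves Proposition~\ref{body}.\qed

\section{Proof of the main results}\label{final}

\subsection{A bound for all admissible points}

\begin{prop}\label{upper}
Every admissible $\theta$ with $\kappa(\theta)\le n$ satisfies $\dd(\theta)\le\kappa(\theta)$.
\end{prop}
\begin{proof}
We first bound the size of the codes. Let $V$ be a vector bundle on $\fM$. The locus $\Delta\ne0$ has finite stabilisers and an affine coarse space. So for suitable $e,c>0$, the sections of $\Sym^eV^\vee\otimes\cO(c)$ have no common zero on $V\setminus0$ over this locus. It follows that the slopes of $V$ at $\theta$ are at most $c/e$. Apply this to the bundle that defines a presentation $[U/\GL_N]$ of $\fM$, and to its dual. We find that all our points are represented by pairs of height at most $X^{c'}$, with $c'$ fixed.

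For $0\le t\le n$, the codes of admissible points with $\kappa\le t$ therefore form a countable intersection of definable sets, of finite dimension $\phi(t)$. This dimension is attained. The function $\phi$ is non-decreasing and right continuous. So for each $\eps>0$ there is an admissible $\theta$ that maximises $\dd-(1+\eps)\kappa$ subject to $\kappa\le n$.

By Proposition~\ref{descent} this $\theta$ is balanced. By Proposition~\ref{body} the maximum is at most zero. Now let $\eps\to0$.
\end{proof}

\subsection{The tail estimate}

\begin{proof}[Proof of Theorem~\ref{tail}]
Since $\Delta$ is a squarefree polynomial, it vanishes modulo $p^2$ on $O(p^{2n-2})$ residue classes. The primes $M<p\le X^{1/2}$ therefore contribute $O(X^n/M)$.

Suppose that there is no $\delta>0$ for which the primes $p>X^{1/2}$ contribute $O(X^{n-\delta})$. Then they contribute $X^{n-o(1)}$ along a sequence of values of $X$. In the ultrapower we obtain $s$ and $p$ as in Proposition~\ref{lift}. Let $\theta$ be the resulting point. By Proposition~\ref{upper} we have $\dd(\theta)=\kappa(\theta)=n$.

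The sheaf $\theta_\KK$ is reducible, so Proposition~\ref{body} shows that $\theta$ is not balanced. A strict inequality in \eqref{gain} would give $\dd(\tilde\theta)>\kappa(\tilde\theta)$, contrary to Proposition~\ref{upper}. So $\theta$ is in the exceptional case of Proposition~\ref{descent}.

The isomorphism in that case is given by a generator of $\eta|_Z$ whose square is constant. By Lemmas~\ref{thin} and~\ref{full}, $\eta$ is trivial. The field of $Z$ has no quadratic subfield, so the generator is itself constant. Thus all slopes of $H^0(W_P)\subset Q_P$ are positive. This contradicts Proposition~\ref{lift}.
\end{proof}

\subsection{A squarefree sieve}

\begin{proof}[Proof of Theorem~\ref{sqfree}]
The conditions at the primes $p\le M$ define a set of density $\prod_{p\le M}\rho_p$. By Theorem~\ref{tail}, the other primes remove a set of upper density $O(1/M)$. Let $M\to\infty$.
\end{proof}

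\begin{proof}[Proof of Theorem~\ref{bertini}]
The divisor of $s$ is regular if and only if $s\notin\fm_x^2$ for every closed point $x$. For the points above $p$, this is a condition on $s$ modulo $p^2$. For all large $p$, its failure implies $p^2\mid\Delta(s)$. So the previous argument shows that $\mu_d$ exists and is the product of the local densities.

To find the limit, choose $s$ at random in $H^0(\cX,\cO(d))\otimes\widehat\Z$, and put $n=\deg\cO_E(d)$. Write $N(x)$ for the size of the residue field of $x$. Fix $M$. For large $d$, Serre vanishing shows that the events $s\in\fm_x^2$ with $N(x)\le M$ are independent and have probabilities $N(x)^{-3}$. It remains to show that the other points contribute little, uniformly in large $d$.

Suppose that the fibre at $p$ is smooth, and let $x$ be a point of degree $e$ on it. If $2e<n$, Riemann--Roch shows that $s\in\fm_x^2$ has probability $N(x)^{-3}$. These probabilities sum to $O(1/M)$ over $N(x)>M$. If $2e\ge n$, then either $s$ vanishes on the fibre or its divisor there is $2x$. This has probability $O(p^{1-n/2})$ for each $p$, and the sum over $p$ tends to zero as $d\to\infty$.

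The other fibres have finitely many reduced irreducible components. Take $M$ larger than $N(x)$ for their singular points. For large $d$, restriction of sections to each component is surjective, and the probability that $s$ vanishes on a component tends to zero. By Riemann--Roch, the probability that the restriction is non-zero and has a double zero at a smooth point $x$ is $O(N(x)^{-2})$. These probabilities also sum to $O(1/M)$.

Letting $d\to\infty$ and then $M\to\infty$, we get $\mu_d\to\prod_x(1-N(x)^{-3})=\zeta_\cX(3)^{-1}$.
\end{proof}

\end{document}
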